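\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand\div{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}_0}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\title[Flexibility on product manifolds]{Flexibility of Einstein metrics and Ricci solitons on product manifolds}
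\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed manifold of positive Ricci curvature carries a positive Einstein metric after taking its product with suitable Stiefel manifolds. The geometry of the original factor can be prescribed up to an arbitrarily small error: a weighted metric is a smooth limit of orbit spaces of such Einstein metrics if and only if its Bakry--\'Emery Ricci curvature is at least the Einstein constant. The construction starts from the warping deformations that are obstructed in the rigidity theory of product solitons.
\end{abstract}
\maketitle

\section{Introduction}

After rescaling, a gradient shrinking Ricci soliton is a solution $(g,f)$ of
\begin{equation}\label{eq:soliton}
\Ric_f:=\Ric+\Hess f=g .
\end{equation}
Such solitons model singularities of the Ricci flow, and those with constant $f$ are the positive Einstein metrics. One would like to know which closed manifolds carry them, and how strongly the equation constrains their geometry.

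On products, the constraint can be very strong. Sun and Zhu \cite{SZ} proved that the product metric on $S^2\times S^2$ is isolated among shrinking solitons, as is the product metric on $S^2\times N$ for a class of Einstein manifolds $N$. These metrics do have infinitesimal deformations, which warp the second factor by an eigenfunction on the first, but the deformations are obstructed at third order.

In this paper we show that the same deformations lead to the opposite behaviour when the second factor is allowed to be large. Our first result is a general existence theorem. By a Stiefel manifold we mean a space $O(d)/O(d-r)$ of orthonormal $r$-frames in $\R^d$, with $r<d$; spheres are included.

\begin{theorem}\label{thm:main1}
Let $X$ be a closed manifold that admits a metric of positive Ricci curvature, or more generally a pair $(g,f)$ with $\Ric_f>0$. For every $q$, there is a $q$-connected product $Y$ of Stiefel manifolds such that $X\times Y$ admits an Einstein metric of positive scalar curvature.
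\end{theorem}

So three properties of a closed manifold become equivalent once products with Stiefel manifolds are allowed: carrying positive Ricci curvature, carrying a shrinking soliton, and carrying a positive Einstein metric. The factor $Y$ is needed. For instance, $\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ has positive Ricci curvature for all $k$ \cite{SY}, but the Hitchin--Thorpe inequality rules out Einstein metrics for $k\geq9$. The theorem also applies to all Fano manifolds, to $\#_k\mathbb{CP}^2$ \cite{P1}, and to all closed simply connected spin $5$-manifolds \cite{RT}.

We can also control the metrics. Suppose a compact Lie group $G$ acts transitively on $Y$ and trivially on $X$. The \emph{orbit space} of a $G$-invariant pair $(\hat g,\hat f)$ on $X\times Y$ is the pair $(g,f)$ on $X$ for which the projection is a Riemannian submersion pushing $e^{-\hat f}dV_{\hat g}$ forward to $e^{-f}dV_g$. For an Einstein metric we take $\hat f$ to be a constant of our choice, so $e^{-f}$ is proportional to the volume of the orbits. We call an invariant Einstein metric \emph{nondegenerate} if the Einstein operator $\Delta_E=\Delta+2\operatorname{Rm}$ has no kernel on invariant symmetric $2$-tensors. Such a metric is infinitesimally rigid among invariant solitons.

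Fix a distance that induces the $C^\infty$ topology on pairs $(g,f)$. On a single manifold, nondegenerate Einstein metrics can approximate any compact family.

\begin{theorem}\label{thm:main2}
Let $\mathcal K$ be a compact set of pairs $(g,f)$ with $\Ric_f\geq g$ on a closed manifold $X$, and let $\eps>0$. There is a product $Y$ of Stiefel manifolds, with a transitive action of a compact group $G$, such that every element of $\mathcal K$ is within $\eps$ of the orbit space of a nondegenerate $G$-invariant metric $\hat g$ on $X\times Y$ with $\Ric(\hat g)=\hat g$.
\end{theorem}

We deduce these two statements from a characterisation of the limits of orbit spaces.

\begin{theorem}\label{thm:main3}
Let $X$ be a closed manifold, not necessarily connected, and let $q\geq1$. For a smooth pair $(g,f)$ on $X$, the following are equivalent.
\begin{enumerate}
\item $\Ric_f\geq g$.
\item $(g,f)$ is a $C^\infty$ limit of orbit spaces of invariant solutions of \eqref{eq:soliton} on manifolds $X\times Y_i$, with $Y_i$ compact homogeneous.
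\item $(g,f)$ is a $C^\infty$ limit of orbit spaces of nondegenerate invariant Einstein metrics, with Einstein constant $1$, on manifolds $X\times Y_i$, where each $Y_i$ is a $q$-connected product of Stiefel manifolds.
\end{enumerate}
\end{theorem}

The implication $(2)\Rightarrow(1)$ is due to Lott \cite{L1}, and the new assertion is $(1)\Rightarrow(3)$. It says that the inequality $\Ric_f\ge g$ is the only closed, dimension-independent condition that the Einstein equation imposes on these orbit spaces. The proof gives no effective bound on $\dim Y_i$.

\subsection*{Background}

Koiso \cite{Ko} found Einstein metrics, on $\mathbb{CP}^{2n}\times S^2$, that are isolated in spite of having infinitesimal deformations. For solitons, the corresponding rigidity of complex projective spaces is due to Kr\"oncke \cite{Kr} and Li--Zhang \cite{LZ}. Products with $S^2$ were treated in \cite{SZ}, and Fang--Li \cite{FL} recently proved that rigidity passes from a compact soliton to its products with Euclidean spaces.

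On the side of existence, positive Einstein metrics have mostly come from special structures or special topology. Examples include homogeneous metrics \cite{Be,J}, bundles over K\"ahler--Einstein manifolds and orbifolds \cite{WZ,BGK}, and metrics of cohomogeneity one \cite{Bo}. Very recently, torus symmetry has produced positive Einstein metrics on infinitely many four-manifolds \cite{O,LS,BL,CS}, and Buttsworth--Wood \cite{BW} have found an irreducible compact soliton that is neither Einstein nor K\"ahler. In the bundle and warped product constructions, the base has to solve a determined elliptic system of its own, such as the K\"ahler--Einstein or quasi-Einstein equation. We know of no earlier construction of closed Einstein manifolds that asks only for a curvature inequality on the base.

\subsection*{Warping deformations in large dimension}

Let $\Ric(g_N)=g_N$, with $\dim N=k$, and consider $g+e^{2u/\sqrt k}g_N$ on $X\times N$. In terms of the orbit space $(g,f)$ and the drift Laplacian $\Delta_f$, equation \eqref{eq:soliton} reads
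\[
\Ric_f=g+du\otimes du,\qquad \Delta_fu=\sqrt k\,\big(e^{-2u/\sqrt k}-1\big).
\]
The second equation linearises to $\Delta_fu=-2u$. For $X=S^2$, this gives the deformations studied in \cite{SZ}, up to diffeomorphism. As $k\to\infty$ the nonlinearity of the second equation disappears, while the effect of $u$ on the first equation remains. Large fibres therefore supply eigenfunctions of eigenvalue $2$ as source terms for the Ricci curvature of $X$. We will build every positive source term, approximately, out of these.

\subsection*{Proof strategy}

We work with solitons coupled to a map $\phi$ into a Riemannian manifold with metric $h$ and potential $V$:
\begin{equation}\label{eq:coupled}
\Ric_f=g+\phi^*h,\qquad \tau_f\phi=\tfrac12\nabla V .
\end{equation}
Here $\tau_f\phi=\tr\nabla d\phi-d\phi(\nabla f)$. Systems of this type arise by dimensional reduction \cite{L2}; see also \cite{M}. The proof has three steps.

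First, any generic pair with $\Ric_f>g$ is part of a nondegenerate solution of \eqref{eq:coupled} with Euclidean target. One takes $\phi$ to be a Nash embedding of $\Ric_f-g$ and then chooses $V$ to fit. This use of Nash's theorem follows Tao's work on potential wells \cite{T}.

Second, we trade the arbitrary potential $V$ for finitely many eigenfunctions on a larger manifold. An eigenfunction on a very small fibre forces an eigenvalue of that fibre to take a prescribed value. Under such constraints, the scalar curvatures of several small fibres can add up to an approximation of any $V$. The limit involved is resonant, and we avoid the resonances by the method of Malchiodi--Montenegro \cite{MM}.

Third, we remove the eigenfunctions. Their eigenvalues are large, whereas a large fibre supplies only the eigenvalue $2$. The key calculation shows that a large Stiefel manifold carrying eigenfunctions of eigenvalue $\mu$ behaves like a matrix of eigenfunctions of eigenvalue $2\mu$. So we can halve all the eigenvalues at the cost of more Stiefel factors. Repeating this, with two adjustments, we reach the eigenvalue $2$ and then an uncoupled soliton. A spectral condition forces this soliton to be Einstein.

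\subsection*{Organisation of the paper}

Section \ref{sec:prelim} sets up the perturbation theory for \eqref{eq:coupled}. The tools for the three steps are developed in Sections \ref{sec:nash}, \ref{sec:linear} and \ref{sec:remove}, and the main theorems are proved in Section \ref{sec:proof}. Appendix \ref{app:curv} contains the curvature formulae, and Appendix \ref{app:stiff} the analysis of the resonant limit.

\section{Preliminaries}\label{sec:prelim}

Let $B$ be a closed manifold with an action of a compact Lie group $G$, possibly trivial. Metrics, weights, maps, vector fields and variations on $B$ are assumed to be $G$-equivariant. We write $\div_f=e^f\div e^{-f}$ and $\Delta_f=\div_f\nabla$. We denote by $\spec(B)$ the spectrum of $-\Delta_f$ on \emph{all} functions, invariant or not.

\subsection{Coupled solitons}

A \emph{target} is an invariant open subset of a finite-dimensional $G$-representation, with an invariant metric $h$ and an invariant function $V$. Additive constants in $V$ are ignored. A \emph{coupled soliton} is a solution of \eqref{eq:coupled}. It has $\Ric_f\geq g$, so the weighted Bochner formula gives
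\begin{equation}\label{eq:bochner}
H^1(B;\R)=0,\qquad 1\notin\spec(B).
\end{equation}

For $\Xi=(g,\phi)$, put $\cD=|d\phi|^2+V(\phi)$ and
\begin{align*}
\Phi(\Xi,f)&=\big(2(\Ric_f-g-\phi^*h),\ -\tau_f\phi+\tfrac12\nabla V\big),\\
S(\Xi,f)&=2\Delta f-|\nabla f|^2+R+2f-\cD .
\end{align*}
Let $dm=e^{-f}dV_g$. We give variations $\xi=(\dot g,\dot\phi)$ the norm $\|\xi\|^2=\int(\frac14|\dot g|^2+|\dot\phi|^2)\,dm$, and vector fields the norm of $L^2(dm)$. The infinitesimal action of diffeomorphisms and its adjoint are
\[
KZ=(\mathcal L_Zg,\ d\phi(Z)),\qquad K^*\xi=-\tfrac12\div_f\dot g+\langle\dot\phi,d\phi\rangle .
\]
We have two identities:
\begin{equation}\label{eq:identities}
\Phi(\Xi,f+v)=\Phi(\Xi,f)+K\nabla v,\qquad K^*\Phi=-\tfrac12\nabla S .
\end{equation}
The first is immediate. The second follows from $2\div_f\Ric_f=d(2\Delta f-|\nabla f|^2+R)$ and $\div_f\phi^*h=\langle\tau_f\phi,d\phi\rangle+\frac12d|d\phi|^2$. In particular, $S$ is locally constant on a coupled soliton.

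When $dm$ is held fixed, $f$ is determined by $g$, and we write $\Phi(\Xi)$. By Perelman's first variation formula \cite{P2}, $\Phi(\Xi)$ is the gradient of $\cF(\Xi)=-\frac12\int S\,dm$. At a coupled soliton, define
\[
L=D\Phi+2KK^* .
\]
This operator is self-adjoint. Since $\dot f=\frac12\tr\dot g$, its principal part is $-\Delta$. We call the coupled soliton \emph{nondegenerate} if $L$ is invertible on equivariant variations. For an Einstein metric with no map, $L=-\Delta_E$, so this agrees with the earlier definition.

\subsection{Perturbation}

The following lemma is a form of Perelman's argument that compact solitons are gradient. It allows us to use DeTurck's gauge fixing.

\begin{lemma}\label{lem:gauge}
If $S(\Xi,f')$ is locally constant, then for every $f$ and $Z$,
\[
\|\Phi(\Xi,f')\|\leq\|\Phi(\Xi,f)+KZ\|,
\]
where both norms use the weight $e^{-f'}$.
\end{lemma}
\begin{proof}
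By \eqref{eq:identities}, the two sections differ by an element of the image of $K$, and $\Phi(\Xi,f')$ is orthogonal to this image.
\end{proof}

Such an $f'$ exists near any coupled soliton. Indeed, the derivative of $S$ in $f$ is $2(\Delta_f+1)$, which is invertible by \eqref{eq:bochner}. So if $g$ and $\cD$ are perturbed slightly, there is a unique nearby $f'$ that leaves $S$ unchanged, and it depends smoothly on $(g,\cD)$. We call it the \emph{corrected weight}.

\begin{lemma}\label{lem:persist}
Suppose that targets $(h_i,V_i)$ converge in $C^\infty_{loc}$ to $(h,V)$. Then every nondegenerate coupled soliton for $(h,V)$ is a smooth limit of nondegenerate coupled solitons for $(h_i,V_i)$.
\end{lemma}
\begin{proof}
Let $\Xi$ be the given solution and fix its measure. By the implicit function theorem and elliptic regularity, the equations
\begin{equation}\label{eq:deturck}
\Phi_i(\Xi+\xi)+2K_{\Xi+\xi}K_\Xi^*\xi=0
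\end{equation}
have solutions $\xi_i\to0$ in $C^\infty$. With the corrected weights, these are coupled solitons by Lemma \ref{lem:gauge}. The coefficients of their operators $L_i$ converge to those of $L$, so $L_i$ is invertible for large $i$.
\end{proof}

A target is \emph{linear} if it is a sum $E=\bigoplus E_\alpha$ of orthogonal representations, with $V=-\sum\mu_\alpha|\phi_\alpha|^2$. The second equation in \eqref{eq:coupled} is then $\Delta_f\phi_\alpha=-\mu_\alpha\phi_\alpha$, and we call $\mu_\alpha\in\R$ the \emph{eigenvalue} of the summand $E_\alpha$.

\begin{lemma}\label{lem:zero}
Given a nondegenerate coupled soliton, add to its target a linear summand $E'$ of eigenvalue $\mu$, and extend $\phi$ by zero. The result is nondegenerate, provided $\mu$ is not an eigenvalue of $-\Delta_f$ on equivariant maps $B\to E'$.
\end{lemma}
\begin{proof}
The new operator is $L\oplus(-\Delta_f-\mu)$.
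\end{proof}

\subsection{Homogeneous fibres}

Let a compact group $G'$ act transitively on $N$. A $G'$-invariant metric on $B\times N$ consists of a metric $g$ on $B$, invariant metrics $\gamma(x)$ on $N$, and an invariant horizontal distribution, with curvature $\Omega$ and covariant derivative $D$. If $f$ is the weight of the orbit space, then $\hat f=f+\frac12\log\det\gamma$, where the determinant is relative to a fixed invariant metric of unit volume. Consider a map $\psi$ from $B\times N$ to a linear target $E$. By \eqref{eq:reduction}, its function $S$ equals $2\Delta f-|\nabla f|^2+R_g+2f-\cD$, where now
\begin{equation}\label{eq:density}
\cD=\tfrac14|D\gamma|^2+\tfrac14|\Omega|^2-R_\gamma-\log\det\gamma+|d\psi|^2-\sum\mu_\alpha|\psi_\alpha|^2 .
\end{equation}

\begin{lemma}\label{lem:reduce}
Suppose $N$ has no nonzero $G'$-invariant vector field. Then $G\times G'$-equivariant coupled solitons on $B\times N$ with linear target $E$ correspond to coupled solitons on $B$ with the following target. Its points are pairs $(\gamma,\psi)$ of an invariant metric on $N$ and a $G'$-equivariant map $N\to E$, and
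\[
h=\tfrac14|\dot\gamma|_\gamma^2+|\dot\psi|^2,\qquad
V=-R_\gamma-\log\det\gamma+|d\psi|_\gamma^2-\sum\mu_\alpha|\psi_\alpha|^2 .
\]
The correspondence preserves nondegeneracy.
\end{lemma}
\begin{proof}
Invariant symmetric tensors on $B\times N$ have no mixed components, and invariant vector fields are tangent to $B$. So the two problems have the same configurations, the same norms and the same $K$. They have the same $\cF$ by \eqref{eq:density}. Since $\Phi$ is equivariant at an equivariant configuration, they also have the same $\Phi$ and $L$.
\end{proof}

For $N=S^k$ and $G'=O(k+1)$, we fix $\kappa>0$ and parametrise the round metrics by writing their Einstein constant as $\kappa e^{-2u/\sqrt k}$. Then
\begin{equation}\label{eq:sphere}
\tfrac14|\dot\gamma|^2=\dot u^2,\qquad -R_\gamma-\log\det\gamma=-k\kappa e^{-2u/\sqrt k}-2\sqrt k\,u .
\end{equation}
Let $\mathcal H_\ell$ be the space of spherical harmonics of degree $\ell$. The equivariant maps $S^k\to\mathcal H_\ell$ form a line, on which $-\Delta_\gamma$ acts by
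\begin{equation}\label{eq:harmonic}
\frac{\ell(\ell+k-1)}{k-1}\,\kappa e^{-2u/\sqrt k}.
\end{equation}

\section{Coupled solitons with arbitrary potential}\label{sec:nash}

\begin{proposition}\label{prop:nash}
Suppose $\Ric_f>g$ on $X$ and $2\notin\spec(X)$. There are an embedding $u:X\to(-\infty,0)^p$ and a function $U\in C^\infty(\R^p)$ such that $(g,f,u)$ is a nondegenerate coupled soliton for the Euclidean metric and the potential $U$.
\end{proposition}
\begin{proof}
Recall that a map is \emph{free} if its first and second partial derivatives are linearly independent at each point. Composing any embedding with the map $x\mapsto(x_i,x_ix_j)$ gives a free embedding $u'$. Scale it so that $\Ric_f-g-du'\cdot du'$ is positive definite, and let $u''$ be an isometric embedding of this metric \cite{N}. Then $u=(u',u'')$ is a free embedding with $du\cdot du=\Ric_f-g$. Translate it into $(-\infty,0)^p$.

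Prescribe $U$ along $u(X)$ by the equation $S=0$, and its normal derivative by $(\nabla U)^\perp=2(\Delta_fu)^\perp$. The first component of $\Phi$ now vanishes, and the second is tangent to $u(X)$. Since $K^*\Phi=0$ by \eqref{eq:identities}, the second vanishes too.

It remains to achieve nondegeneracy. Diffeomorphism invariance and \eqref{eq:identities} give
\begin{equation}\label{eq:DPhiK}
D\Phi(KZ)=K\nabla\div_fZ .
\end{equation}
Let $\Delta_H=-\Delta_f+\Ric_f$ be the weighted Hodge Laplacian. From $\div_f\mathcal L_Zg=\Delta_fZ+\nabla\div_fZ+\Ric_f(Z)$ we obtain
\[
2K^*K+\nabla\div_f=\Delta_H-2,\qquad\text{and hence}\qquad LK=K(\Delta_H-2).
\]
The operator $\Delta_H-2$ is injective. Indeed, if $\Delta_HZ=2Z$, then $\div_fZ=0$ because $2\notin\spec(X)$. It follows that $KZ=0$, and then $Z=0$ because $u$ is an immersion. Taking adjoints, every $\xi\in\ker L$ satisfies $K^*\xi=0$, and so also $D\Phi(\xi)=0$.

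Let $\Pi(\dot g,\dot u)=(0,\dot u^\perp)$. We claim that $\Pi$ is injective on $\ker L$. Suppose $L\xi=0$ and $\Pi\xi=0$. Then $\xi-KZ=(\dot g,0)$ for some $Z$ and $\dot g$. By \eqref{eq:DPhiK}, the second component of $D\Phi(\dot g,0)$ is tangent to $u(X)$. Its normal part is $\dot g^{ij}(\partial_i\partial_ju)^\perp$, so freeness gives $\dot g=0$. Thus $\xi=KZ$, and $K^*\xi=0$ implies $\xi=0$.

Finally, add $t\operatorname{dist}(\cdot,u(X))^2$ to $U$ near $u(X)$. This preserves the solution and changes $L$ to $L+t\Pi$. Since $\langle\Pi\xi,\xi\rangle$ is positive definite on $\ker L$, the new operator is invertible for small $t>0$.
\end{proof}

\section{Reduction to linear targets}\label{sec:linear}

The goal of this section is the following.

\begin{proposition}\label{prop:linear}
Suppose $\Ric_f>g$ on $X$ and $1,2,3,4\notin\spec(X)$. Let $m\geq3$ and $N=O(m+2)/O(m)$. There are nondegenerate equivariant coupled solitons with linear targets, on manifolds $B=X\times N^J\times(S^k)^p$ with $k\geq m$, whose orbit spaces are arbitrarily close to $(g,f)$. Moreover, all summands of the target have eigenvalue greater than $4$, and $2,4\notin\spec(B)$.
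\end{proposition}

\subsection{A constrained fibre}

Regard $N$ as the space of orthonormal pairs $(y_1,y_2)$ in $\R^{m+2}$. It is acted on by $O(m+2)\times\{\pm1\}^2$, where the second factor changes the signs of $y_1$ and $y_2$. The isotropy representation has three inequivalent nontrivial summands. So the invariant metrics are
\[
\gamma_z=z_1^{-1}|dy_1^\perp|^2+z_2^{-1}|dy_2^\perp|^2+z_3^{-1}\langle y_1,dy_2\rangle^2,\qquad z\in\R^3_+,
\]
where $\perp$ denotes the part orthogonal to $y_1,y_2$. By \eqref{eq:stiefel}, the scalar curvature is
\[
R(z)=m^2(z_1+z_2)-\frac m2\left(\frac{z_1z_2}{z_3}+\frac{z_3(z_1-z_2)^2}{z_1z_2}\right).
\]

For $a=1,2$, let $E_a$ be $\R^{m+2}$ twisted by the $a$th sign. The equivariant maps $N\to E_a$ are the multiples of $y_a$, with Laplace eigenvalue $\lambda_a(z)=mz_a+z_3$. Let $E_3$ be the space of traceless symmetric matrices. The equivariant maps $N\to E_3$ are spanned by $P_a=y_ay_a^T-I/(m+2)$, $a=1,2$. Differentiating twice along the coordinate rotations gives
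\[
-\Delta P_1=2z_1\big((m+1)P_1+P_2\big)+2z_3(P_1-P_2),
\]
and symmetrically for $P_2$. At $z=(1+t,1-t,s)$, the matrix of $-\Delta$ in the basis $P_1+P_2$, $P_1-P_2$ is therefore
\begin{equation}\label{eq:matrix}
\begin{pmatrix}2(m+2)&2(m+2)t\\ 2mt&2m+4s\end{pmatrix}.
\end{equation}
Near the ray through $z^0=(1,1,2)$, the operator has two distinct eigenvalues $\lambda_3(z)<\lambda_4(z)$ on this space. Put $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ and $e^0=\lambda(z^0)$. For $e\in\R^3$ and equivariant maps $\psi_a:N\to E_a$, define
\[
\cV(z,\psi;e)=-R(z)+\sum_{a=1}^3\big(|d\psi_a|^2_{\gamma_z}-e_a|\psi_a|^2\big).
\]

\begin{lemma}\label{lem:gadget}
For $e$ in a conical neighbourhood of $e^0$, the function $\cV(\,\cdot\,;e)$ has a nondegenerate critical point $(z(e),\psi(e))$, depending smoothly on $e$, with $z(e^0)=z^0$. The maps $z(e)$ and $\psi(e)$ are homogeneous of degrees $1$ and $0$. The critical value is $F(e)=-R(z(e))$, and the Hessian of $F$ at $e^0$ takes both signs.
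\end{lemma}
\begin{proof}
By \eqref{eq:matrix} and homogeneity, $d\lambda_3=(m+2)(dz_1+dz_2)$ at $z^0$. So $\lambda$ is a coordinate system near the ray through $z^0$, and we may define $F$ by $F(\lambda(z))=-R(z)$. At $z^0$ we have
\[
dR=\Big(m^2-\frac m4\Big)(dz_1+dz_2)+\frac m8dz_3=\sum_a p_a^0\,d\lambda_a,
\]
where
\[
p_1^0=p_2^0=\frac m{16},\qquad p_3^0=\frac{m(15m-4)}{16(m+2)} .
\]
These numbers are positive.

Expand $\psi$ in unit eigenfunctions for $\lambda_1,\dots,\lambda_4$, with coefficients $\sqrt{p_1},\sqrt{p_2},\sqrt{p_3},\psi'$. In the coordinates $(\lambda,p,\psi')$,
\[
\cV=F(\lambda)+\sum_{a=1}^3p_a(\lambda_a-e_a)+(\lambda_4-e_3)\psi'^2 .
\]
This has a nondegenerate critical point at $\lambda=e$, $p=-\nabla F(e)$, $\psi'=0$, with the stated homogeneity and critical value.

At $z^0$, the pullback of $D^2F$ by $d\lambda$ is $D^2(-R+p_3^0\lambda_3)$. In the direction $(0,0,1)$ this equals $m/8>0$. By \eqref{eq:matrix},
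\[
\lambda_3(1+t,1-t,2)=2(m+2)-m(m+2)t^2+O(t^4).
\]
So in the direction $(1,-1,0)$ it equals $\frac{15}2m-\frac18m^2(15m-4)$, which is negative for $m\geq3$.
\end{proof}

\subsection{Two approximation lemmas}

\begin{lemma}\label{lem:ridge}
Let $P$ be a polynomial on $\R^p$. There are a fixed $J$, and sequences of vectors $l_1,\dots,l_J\in\R^p_+$ tending to $0$ and of real numbers $c_1,\dots,c_J$, along which
\[
\sum_{j=1}^J\frac{c_j}{1+\langle l_j,u\rangle}\to P(u)\qquad\text{in }C^\infty_{loc}.
\]
\end{lemma}
\begin{proof}
We may assume that $P$ is homogeneous of degree $s$. The Taylor polynomials of degree $s$ of the functions $(1+\langle l,u\rangle)^{-1}$, $l\in\R^p_+$, span all polynomials of degree at most $s$, since their coefficients are nonzero multiples of distinct monomials in $l$. So some combination $Q$ of these functions satisfies $Q(u)=P(u)+O(|u|^{s+1})$. Then $\eps^{-s}Q(\eps u)\to P(u)$ as $\eps\to0$.
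\end{proof}

The second lemma eliminates variables in which the potential is very steep. It makes no assumption on the signature of the Hessian, and it is proved in Appendix \ref{app:stiff}.

\begin{lemma}\label{lem:stiff}
Let $h_\delta$ be metrics, and $U_\delta,H_\delta$ functions, in variables $(u,w)$ near $\{w=0\}$, all depending smoothly on $\delta$ near $0$. Suppose $H_\delta$ and $\partial_wH_\delta$ vanish at $w=0$, and $\partial_w^2H_0(u,0)$ is invertible. Let $(g,f,u)$ be a nondegenerate coupled soliton on $X$ for the restriction of $(h_0,U_0)$ to $\{w=0\}$. Then, along some sequence $\delta\downarrow0$, there are nondegenerate coupled solitons for $(h_\delta,\,U_\delta+\delta^{-2}H_\delta)$ that converge smoothly to $(g,f,(u,0))$.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:linear}}

Start with the solution given by Proposition \ref{prop:nash}. We change its target three times. Each time, the new solution is nondegenerate and its components $(g,f,u)$ are as close as we wish to the previous ones. In particular, we keep $u_i<0$ and $1,2,3,4\notin\spec(X)$.

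\emph{Step 1.} Approximate $U+2|u|^2$ by a polynomial, and apply Lemma \ref{lem:ridge}. Write $\rho_j=1+\langle l_j,u\rangle$, and set
\begin{equation}\label{eq:target1}
\begin{split}
h&=|du|^2+\frac{2m+1}4\sum_j(d\log\rho_j)^2,\\
V&=-2|u|^2+\sum_j\Big(\frac{c_j}{\rho_j}+(2m+1)\log\rho_j\Big).
\end{split}
\end{equation}
For a given polynomial, $J$ is fixed and $\rho_j\to1$. So these targets approximate $(|du|^2,U)$, and by Lemma \ref{lem:persist} we may pass to one of them.

\emph{Step 2.} By Lemma \ref{lem:gadget}, we can choose $v_j\in\R^3$ with $\frac12D^2F_{e^0}(v_j,v_j)=c_j$. Put
\[
e_j(u)=\rho_j(u)e^0+\delta v_j,\qquad \mathbf b=\delta^{-2}R(z^0)\sum_jl_j\in\R_+^p .
\]
Here $R(z^0)=2m^2-m/4>0$. For each $j$, introduce variables $(z_j,\psi_j)$ as in Lemma \ref{lem:gadget}, and let $\gamma_j=\delta^2\gamma_{z_j}$. Consider the target
\begin{equation}\label{eq:target2}
\begin{split}
h&=|\dot u|^2+\sum_j\big(\tfrac14|\dot\gamma_j|_{\gamma_j}^2+|\dot\psi_j|^2\big),\\
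V&=-2|u|^2+\langle\mathbf b,u\rangle+\sum_j\big(\delta^{-2}\cV(z_j,\psi_j;e_j(u))-\log\det\gamma_j\big).
\end{split}
\end{equation}
Define
\[
w_j=(z_j,\psi_j)-\big(z(e_j(u)),\psi(e_j(u))\big),\qquad
H_\delta=\sum_j\big(\cV(z_j,\psi_j;e_j(u))-F(e_j(u))\big).
\]
By Lemma \ref{lem:gadget}, $H_\delta$ satisfies the hypotheses of Lemma \ref{lem:stiff}. Since $F$ is homogeneous of degree one,
\[
\delta^{-2}F(e_j(u))=-\delta^{-2}R(z^0)\rho_j+\delta^{-1}DF_{e^0}(v_j)+\frac{c_j}{\rho_j}+O(\delta).
\]
Up to constants, the divergent terms cancel against $\langle\mathbf b,u\rangle$. Hence $U_\delta=V-\delta^{-2}H_\delta$ extends smoothly to $\delta=0$ after a constant is subtracted, and so does $h$.

At $\delta=0$ and $w=0$, we have $z_j=\rho_jz^0$, and $\psi_j$ is constant. Since $\dim N=2m+1$, the restricted target is exactly \eqref{eq:target1}. By Lemma \ref{lem:stiff} we may pass to \eqref{eq:target2}. Fix $\delta$ so small that the components of $\delta^{-2}e_j(0)$ exceed $5$, and so that the nonzero Laplace eigenvalues of every $\gamma_j(x)$ exceed $5$.

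\emph{Step 3.} We now interpret each $u_i$ as the size of a sphere $S^k$, using \eqref{eq:sphere} with $\kappa_i=1+\mathbf b_i/(2\sqrt k)$. As $k\to\infty$, the potential in \eqref{eq:sphere} converges to $\mathbf b_iu_i-2u_i^2$, up to a constant.

For each pair $(j,a)$, write the $a$th component of $\delta^{-2}e_j(u)$ as $c+\langle\Gamma,u\rangle$, where $c>5$ and $\Gamma\in\R^p_+$. Put
\[
\ell_i=\lfloor\Gamma_i\sqrt k/2\rfloor,\qquad \Lambda_i=\kappa_i\frac{\ell_i(\ell_i+k-1)}{k-1}.
\]
Take the linear summand $E_a\otimes\mathcal H_{\ell_1}\otimes\dots\otimes\mathcal H_{\ell_p}$ with eigenvalue $c+\sum_i\Lambda_i$, where $E_a$ is attached to the $j$th copy of $N$. Equivariant maps from $N^J\times(S^k)^p$ to this summand are identified with equivariant maps $\psi_{j,a}:N\to E_a$. By \eqref{eq:harmonic}, the contribution of $\psi_{j,a}$ to the potential in Lemma \ref{lem:reduce} is
\[
|d\psi_{j,a}|_{\gamma_j}^2+\Big(\sum_i\Lambda_i\big(e^{-2u_i/\sqrt k}-1\big)-c\Big)|\psi_{j,a}|^2 .
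\]
The coefficient in parentheses converges to $-c-\langle\Gamma,u\rangle$. So the targets given by Lemma \ref{lem:reduce} converge to \eqref{eq:target2}. For large $k$, Lemma \ref{lem:persist} gives a nondegenerate coupled soliton with linear target on $B=X\times N^J\times(S^k)^p$.

\emph{Step 4.} It remains to check the spectrum. Functions with mean zero on the fibres $N^J$ contribute only eigenvalues greater than $4$. For the others, decompose into spherical harmonics of degrees $n_1,\dots,n_p$, with sum $|n|$. This gives the operators
\[
-\Delta_f+\sum_i\frac{n_i(n_i+k-1)}{k-1}\,\kappa_ie^{-2u_i/\sqrt k}\qquad\text{on }X.
\]
For $|n|=0$ we get $\spec(X)$. For $|n|>0$ the potential is strictly greater than $|n|$, because $u_i<0$ and $\kappa_i>1$. So only $|n|\leq3$ matters, and then the potential converges uniformly to $|n|$ as $k\to\infty$. On each component of $X$, the lowest eigenvalue therefore lies in $(|n|,|n|+1)$ for large $k$. The other eigenvalues approach numbers $|n|+\sigma$ with $0\neq\sigma\in\spec(X)$, and none of these is $2$ or $4$. \qed

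\section{Changing the eigenvalues}\label{sec:remove}

In this section, a \emph{solution} is a nondegenerate equivariant coupled soliton with a linear target. Given a solution on $B$, we construct sequences of solutions on products $B\times N_i$, with larger symmetry groups. We say that they are \emph{modelled on} $(N_i,\gamma_i)$ if:
\begin{itemize}
\item the pairs that they induce on $B$ converge smoothly to the given $(g,f)$;
\item their metrics and measures agree, up to factors $1+o(1)$, with $g+\gamma_i$ and with the product of $dm$ and the invariant probability measure.
\end{itemize}
By the min-max principle, the eigenvalues of their drift Laplacians then agree with those of the product, up to a uniform factor $1+o(1)$. This holds both for functions and for equivariant maps into a representation.

\subsection{Halving an eigenvalue}

Let $W$ be an orthogonal $G$-representation of dimension $r$. Let $\St_d(W)$ be the Stiefel manifold of linear isometries $y:W\to\R^d$, with its action of $G\times O(d)$.

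\begin{lemma}\label{lem:halve}
Suppose that a solution on $B$ has a summand $\Sym^2W$ of eigenvalue $2\mu$, where $\mu\geq1$. For large $d$ there are solutions on $B\times\St_d(W)$, modelled on $\frac{d-r}\mu|dy|^2$, in which this summand is
\begin{enumerate}
\item replaced by $\Hom(W,\R^d)$, with eigenvalue $\mu$, if $\mu>1$;
\item deleted, if $\mu=1$.
\end{enumerate}
The other summands and their eigenvalues are unchanged.
\end{lemma}
\begin{proof}
Write $dy=y\theta+dy^\perp$, where $\theta=y^Tdy$ takes values in $\so(W)$. We use the Hilbert--Schmidt norm on matrices. The $O(d)$-invariant metrics on $B\times\St_d(W)$ are
\[
g+\tr\big(dy^\perp A\,(dy^\perp)^T\big)+\langle\beta(\theta+\omega),\theta+\omega\rangle .
\]
Here $A(x)$ and $\beta(x)$ are positive symmetric endomorphisms of $W$ and of $\so(W)$, and $\omega$ is an $\so(W)$-valued $1$-form on $B$. The $O(d)$-equivariant maps to $\Hom(W,\R^d)$ are $y\Psi(x)$, with $\Psi(x)\in\operatorname{End}W$. Maps to the other summands are functions on $B$, and their contribution to $\cD$ does not change.

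Put $\eps=(d-r)^{-1/2}$, $t=\sqrt{1-1/\mu}$ and $\nu=\sqrt{2\mu-2}$. We use the variables
\[
A=\frac{d-2}\mu e^{2\eps a},\qquad \beta=\frac{e^{2b}}{\mu\eps^2},\qquad \omega=\eps\sqrt{2\mu}\,\alpha,\qquad \Psi=\frac t\eps I+\chi+\zeta,
\]
with $a,b,\chi$ symmetric and $\zeta$ skew. If $\mu=1$, omit $\Psi$, $\chi$ and $\zeta$. By \eqref{eq:stiefel}, the terms of \eqref{eq:density} are as follows, up to constants and to errors that are smooth in $\eps$ and vanish at $\eps=0$:
\begin{align*}
\tfrac14|D\gamma|^2+\tfrac14|\Omega|^2&\sim|da|^2+|db|^2+|e^bd\alpha|^2,\\
-R_\gamma&\sim2\mu\eps^{-1}\tr a-2\mu|a|^2+\mu\tr e^{2b},\\
-\log\det\gamma&\sim-2\eps^{-1}\tr a-2\tr b .
\end{align*}
The energy of $y\Psi$ has a horizontal part, a part along $\so(W)$, and a part along $dy^\perp$. We combine the last with the potential. With $\xi_i$ a $\beta$-orthonormal basis of $\so(W)$, the three contributions are
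\begin{align*}
|d\Psi-\omega\Psi|^2&\sim|d\chi|^2+|d\zeta-\nu\alpha|^2,\\
\textstyle\sum_i|\xi_i\Psi|^2&\sim(\mu-1)\tr e^{-2b},\\
\eps^{-2}\tr(A^{-1}\Psi\Psi^T)-\mu|\Psi|^2&\sim-2(\mu-1)\eps^{-1}\tr a+2(\mu-1)|a|^2-4\mu t\langle a,\chi\rangle .
\end{align*}
The terms in $\eps^{-1}$ cancel. So the sum extends smoothly to $\eps=0$, where it equals
\begin{equation}\label{eq:limit}
\begin{split}
&|da|^2+|d\chi|^2-2|a|^2-4\mu t\langle a,\chi\rangle\\
&\quad+|db|^2+\tr\big(\mu e^{2b}+(\mu-1)e^{-2b}-2b\big)+|e^bd\alpha|^2+|d\zeta-\nu\alpha|^2 .
\end{split}
\end{equation}

An invariant vector field is the sum of a field $Z$ on $B$ and a vertical field $\eps\sqrt{2\mu}\,y\vartheta$, where $\vartheta:B\to\so(W)$. In our variables, $K$ and the norms on variations and vector fields also extend smoothly to $\eps=0$. There, $Z$ acts by Lie derivatives, while $\vartheta$ acts by $\dot\alpha=d\vartheta$, $\dot\zeta=\nu\vartheta$. At $\eps=0$, $b=0$, $\alpha=0$, the variations of $a,b,\alpha,\chi,\zeta$ have their standard norms, and a vector field has squared length $|Z|^2+2|\vartheta|^2$.

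The matrix $\left(\begin{smallmatrix}2&2\mu t\\2\mu t&0\end{smallmatrix}\right)$ has eigenvalues $2\mu$ and $-\nu^2$. After a rotation of $(a,\chi)$, the first line of \eqref{eq:limit} therefore describes two linear summands $\Sym^2W$ with these eigenvalues. If $\mu=1$, only the first occurs. Identify the first with the given summand, and set the second, as well as $b,\alpha,\zeta$, equal to zero. This is a critical point of the limiting functional.

At this point, the limiting operator is the direct sum of the given $L$ and three blocks. On the second copy of $\Sym^2W$ it is $-\Delta_f+\nu^2$. On $b$ it is $-\Delta_f+4\mu-2$. On $(\alpha,\zeta)$ its quadratic form is
\begin{align*}
\int\big(|d\alpha|^2+|d\zeta&-\nu\alpha|^2+|\nu\zeta-\div_f\alpha|^2\big)dm\\
&=\int\big(|d\alpha|^2+|\div_f\alpha|^2+\nu^2|\alpha|^2+|d\zeta|^2+\nu^2|\zeta|^2\big)dm .
\end{align*}
All the blocks present are positive definite; when $\mu=1$, this uses $H^1(B;\R)=0$.

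We can now repeat the proof of Lemma \ref{lem:persist}. Equation \eqref{eq:deturck} is an elliptic system on the fixed manifold $B$, smooth in $\eps$, with invertible linearisation at $\eps=0$. It therefore has solutions converging smoothly to the critical point above. Since $\cD$ converges up to constants, the corrected weights exist. Lemma \ref{lem:gauge}, applied on $B\times\St_d(W)$, shows that we have coupled solitons, and they are nondegenerate for large $d$. Finally, $\eps a$, $b$ and $\alpha$ tend to zero, which gives the stated model.
\end{proof}

We also need the spectrum of the model. The $O(d)$-types occurring in $L^2(\St_d(W))$ are indexed by partitions $\pi$ with at most $r$ parts. We call $|\pi|=\sum\pi_i$ the \emph{degree}.

\begin{lemma}\label{lem:spec}
Fix $r$ and $\mu$, and let $d\to\infty$. For the metric $\frac{d-r}\mu|dy|^2$, the Laplace eigenvalues of degree $j$ converge to $j\mu$. Eigenvalues in a bounded range have bounded degree.
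\end{lemma}
\begin{proof}
We have $-\Delta=\frac\mu{d-r}(C_d-\frac12C_r)$, where $C_d\geq C_r\geq0$ are the Casimir operators of $O(d)$ and $O(W)$. On the type $\pi$, $C_d=\sum\pi_i(\pi_i+d-2i)$. Functions of this type are polynomials in $y$ of degree at most $|\pi|$, so $C_r\leq|\pi|(|\pi|+r)$ on them. This proves the first claim. The second follows from $C_d-\frac12C_r\geq\frac12|\pi|(d-2r)$.
\end{proof}

\subsection{Shifting an eigenvalue}

To apply Lemma \ref{lem:halve}, we must enlarge a summand to one of the form $\Sym^2W$ without losing nondegeneracy. The next lemma provides the continuous parameter that makes this possible. Put
\[
\varrho(\kappa,\kappa')=1+\sqrt{1+4\kappa(\kappa-1)+4\kappa'(\kappa'-1)} .
\]

\begin{lemma}\label{lem:shift}
Suppose that a solution on $B$ has a summand $E$ of eigenvalue $\kappa'>1$. Let $\kappa>1$, and suppose that neither $2$ nor $\varrho(\kappa,\kappa')$ is an eigenvalue of $-\Delta_f$ on $G$-invariant functions. Then, along a sequence $k,k'\to\infty$, there are solutions on $B\times S^k\times S^{k'}$ in which $E$ is replaced by
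\[
\R^{k+1}\otimes\big(E\oplus\R^{k'+1}\big),\qquad\text{with eigenvalue }\kappa+\kappa'.
\]
They are modelled on round spheres with Einstein constants $\kappa$ and $\kappa'$.
\end{lemma}
\begin{proof}
Let $T\to\infty$, and take $k=\lfloor T^2\kappa/(\kappa-1)\rfloor$ and $k'=\lfloor T^2\kappa'/(\kappa'-1)\rfloor$. Parametrise the two spheres by $u,u'$ as in \eqref{eq:sphere}. The equivariant maps to the new summand are
\[
(y,y')\mapsto y\otimes\big(\phi+(T+\chi)y'\big),\qquad \phi\in E,\ \chi\in\R .
\]
The target in Lemma \ref{lem:reduce} is Euclidean in these variables. The terms in its potential that involve $\phi$ converge to $-\kappa'|\phi|^2$. The remaining new terms are
\[
-k\kappa e^{-2u/\sqrt k}-2\sqrt k\,u+\kappa(T+\chi)^2\Big(\frac k{k-1}e^{-2u/\sqrt k}-1\Big)
\]
and the same expression in $k',\kappa',u'$. Up to a constant, their sum converges to
\[
-2u^2-2u'^2-4\chi\big(\sqrt{\kappa(\kappa-1)}\,u+\sqrt{\kappa'(\kappa'-1)}\,u'\big).
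\]
This describes three trivial summands, with eigenvalues $2$, $\varrho$ and $2-\varrho<0$. The result follows from Lemmas \ref{lem:zero} and \ref{lem:persist}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Clearly $(3)\Rightarrow(2)$. By \cite{L1}, a lower bound on $\Ric_f$ descends along any Riemannian submersion with compact fibres whose fibre transport preserves the fibre measures up to constants. This applies to orbit spaces, so $(2)\Rightarrow(1)$.

Assume (1). After multiplying $g$ by a suitable constant slightly less than $1$, we have $\Ric_f>g$ and $1,2,3,4\notin\spec(X)$. Apply Proposition \ref{prop:linear} with $m\geq q+2$. We obtain a solution on a manifold $B_0$, with summands $E_\alpha$ of eigenvalues $\mu_\alpha>4$. The set $\Sigma_0=\spec(B_0)$ contains neither $2$ nor $4$.

\emph{Choice of parameters.} Fix an integer $I$ with $2^{I+1}>4+\max\mu_\alpha$. For $s\in(2,3)$, let $\mu=2^Is$, so that $\mu-\mu_\alpha>4$. For $j\in\N$, define
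\begin{align*}
\Sigma_1^j&=\Big\{\sigma+\sum_\alpha\big(n_\alpha(\mu-\mu_\alpha)+n_\alpha'\mu_\alpha\big):\ \sigma\in\Sigma_0,\ n_\alpha,n'_\alpha\in\N,\ \sum_\alpha n_\alpha=j\Big\},\\
\Sigma_2^j&=\{\sigma+j(4-s)+ns:\ \sigma\in\Sigma_0,\ n\in\N\},
\end{align*}
and let $\Sigma_1=\bigcup_j\Sigma_1^j$. The following hold for all but countably many $s$.
\begin{enumerate}
\item[(a)] None of the numbers $\varrho(\mu-\mu_\alpha,\mu_\alpha)$ and $\varrho(4-s,s)$ lies in $\Sigma_0$.
\item[(b)] If $2^{-i}\mu\in\Sigma_1^j$ with $i\in\N$, then $i=0$ and $j=1$.
\item[(c)] No $\Sigma_2^j$ contains $2$, and only $\Sigma_2^1$ contains $4$.
\end{enumerate}
Indeed, the numbers in (a) are strictly increasing in $s$. An element of $\Sigma_1^j$ is $j\mu$ plus a member of a countable set independent of $s$, which gives (b). For (c), outside a countable set of $s$, an element of $\Sigma_2^j$ can equal $2$ or $4$ only if $n=j$, and it is then $\sigma+4j$. Fix such an $s$.

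We now apply Lemmas \ref{lem:shift} and \ref{lem:halve} finitely many times, always to each summand in turn. The model spectra that appear are closed discrete sets, and at each stage we only need them to avoid finitely many numbers. These conditions hold for the actual spectra if each approximation is taken close enough. Throughout, the symmetry group acts transitively on the fibres over $X$. So the spectrum on invariant functions is that of the orbit space, and in any bounded range it stays close to a subset of $\Sigma_0$. By (a), the hypothesis of Lemma \ref{lem:shift} will hold whenever we use it.

\emph{Step 1: a common eigenvalue.} Apply Lemma \ref{lem:shift} to each $E_\alpha$, with $\kappa=\mu-\mu_\alpha$. All summands now have eigenvalue $\mu$. By \eqref{eq:harmonic}, the model spectrum converges to $\Sigma_1$, where $n_\alpha$ and $n_\alpha'$ are the degrees on the two new spheres $S^{k_\alpha}$ and $S^{k'_\alpha}$. Put
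\[
W_\alpha=\R^{k_\alpha+1}\oplus\big(E_\alpha\oplus\R^{k'_\alpha+1}\big).
\]
The new summand is the off-diagonal block of $\Sym^2W_\alpha$. An equivariant map into the two diagonal blocks has $n_\alpha\in\{0,2\}$, and $n_\beta=0$ for $\beta\neq\alpha$. By (b), it cannot have eigenvalue $\mu$. So Lemma \ref{lem:zero} lets us enlarge the summand to $\Sym^2W_\alpha$.

\emph{Step 2: repeated halving.} Suppose that all summands of a solution on $B$ have the form $\Sym^2W$ and have eigenvalue $2\mu'$, where $\mu'>1$ and $\mu'\notin\spec(B)$. Apply Lemma \ref{lem:halve} to each of them. The new summand $\Hom(W,\R^d)$ is the off-diagonal block of $\Sym^2(W\oplus\R^d)$. An equivariant map into the diagonal blocks has degree $0$ or $2$ on the corresponding Stiefel manifold, and degree $0$ on the other new factors. By Lemma \ref{lem:spec}, the eigenvalues of such maps approach $\spec(B)+\{0,2\mu'\}$, which does not contain $\mu'$.

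So we may enlarge each summand to $\Sym^2(W\oplus\R^d)$, with eigenvalue $\mu'$. The full spectrum approaches $\spec(B)+\mu'\N$, which has no new points below $\mu'$. By (b), this step can be carried out for $\mu'=\mu/2,\mu/4,\dots,s$ in succession. At the end, all summands have eigenvalue $s$, and the limiting spectrum is $\Sigma_1+s\N$.

\emph{Step 3: the eigenvalue $4$.} Repeat Step 1 with $\kappa'=s$ and $\kappa=4-s>1$. Note that $\Sigma_1\cap[0,4]=\Sigma_0\cap[0,4]$. So the limiting eigenvalues in $[0,4]$ lie in $\Sigma_2^j$, where $j$ is the total degree on the new spheres of Einstein constant $4-s$. By (c), we obtain a solution whose summands all have the form $\Sym^2W$ and eigenvalue $4$, and whose spectrum does not contain $2$.

\emph{Step 4: conclusion.} Apply Step 2 once more, with $\mu'=2$. Then delete all the summands by Lemma \ref{lem:halve}(2). The result is a nondegenerate invariant solution $(\hat g,\hat f)$ of \eqref{eq:soliton} on $X\times Y$. Its orbit space is as close to $(g,f)$ as we wish. Every factor of $Y$ is a Stiefel manifold $O(d)/O(d-r)$ in which we may take $d-r>q$, so $Y$ is $q$-connected.

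Subtracting the trace of \eqref{eq:soliton} from $S$ shows that $\Delta_{\hat f}\hat f+2\hat f$ is locally constant. But $\hat f$ is invariant, and $2$ is not an eigenvalue on invariant functions. Hence $\hat f$ is locally constant, and $\Ric(\hat g)=\hat g$. This proves (3), with the constant $\hat f$ chosen on each component.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main1} and \ref{thm:main2}]
If $\Ric_f>0$, then $\Ric_f\geq g$ after scaling $g$ down, so Theorem \ref{thm:main1} follows from Theorem \ref{thm:main3}. For Theorem \ref{thm:main2}, choose a finite $\eps/2$-dense subset of $\mathcal K$, and apply Theorem \ref{thm:main3} to the disjoint union of the corresponding copies of $X$.
\end{proof}

\appendix

\section{Curvature formulae}\label{app:curv}

\subsection{Submersions}

In the setting of \eqref{eq:density}, let $v=\frac12\log\det\gamma$. Horizontal transport commutes with $G'$, so it preserves the invariant probability measure on $N$. The fibres therefore have mean curvature vector $-\nabla v$. O'Neill's formula \cite[Chapter 9]{Be} gives
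\[
R_{\hat g}=R_g+R_\gamma-\tfrac14|\Omega|^2-\tfrac14|D\gamma|^2-|\nabla v|^2-2\Delta v ,
\]
where $|\Omega|^2=\sum_{i,j}|\Omega(e_i,e_j)|^2_\gamma$. On functions from $B$ we have $\Delta_{\hat g}=\Delta+\nabla v\cdot\nabla$. Substituting $\hat f=f+v$ yields
\begin{equation}\label{eq:reduction}
R_{\hat g}+2\Delta_{\hat g}\hat f-|\nabla\hat f|^2=R_g+2\Delta f-|\nabla f|^2+R_\gamma-\tfrac14|\Omega|^2-\tfrac14|D\gamma|^2 .
\end{equation}

\subsection{Stiefel manifolds}

Consider the metric $\gamma=\tr(dy^\perp A(dy^\perp)^T)+\langle\beta\theta,\theta\rangle$ on $\St_d(W)$. Let $R_\beta$ be the scalar curvature of the left-invariant metric $\beta$ on $SO(W)$, let $\xi_i$ be a $\beta$-orthonormal basis of $\so(W)$, and let $\Lambda^2A^{-1}$ be the map $\xi\mapsto A^{-1}\xi A^{-1}$. Then
\begin{equation}\label{eq:stiefel}
R_\gamma=R_\beta+(d-r)\Big((d-2)\tr A^{-1}-\tr(\beta\circ\Lambda^2A^{-1})-\frac14\sum_i\tr\big((A^{-1}[\xi_i,A])^2\big)\Big).
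\end{equation}

To see this, use the formula \cite[Chapter 7]{Be}
\[
R=\frac{d-2}2\sum_i\tr(X_i^TX_i)-\frac14\sum_{i,j}\big|[X_i,X_j]_{\mathfrak m}\big|^2_\gamma ,
\]
where $X_i$ is an orthonormal basis of $\mathfrak m=\so(W)\oplus\mathfrak p\subset\so(d)$ and $\mathfrak p=\Hom(W,\R^{d-r})$. The $\mathfrak p$-part of the first sum gives the term in $\tr A^{-1}$. The brackets $[\mathfrak p,\mathfrak p]$ give the term in $\Lambda^2A^{-1}$. What remains is
\[
R_\beta+\frac{d-r}2\sum_i\big(|\xi_i|^2-\tr(A^{-1}\xi_iA\xi_i^T)\big),
\]
which equals the sum of the other two terms.

\section{Steep potentials}\label{app:stiff}

Here we prove Lemma \ref{lem:stiff}. If $\partial_w^2H_0$ has negative eigenvalues, the linearised operator cannot be expected to be invertible for all small $\delta$. Following the method of \cite{MM}, we construct approximate solutions to all orders, and then select values of $\delta$ at which the inverse is polynomially bounded. Let $n=\dim X$, and let $\Xi_0=(g,u)$ be the given solution, with operators $K_0$ and $L_0$.

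\subsection{Approximate solutions}

Fix the measure of $\Xi_0$, and consider the equation
\[
\Phi_\delta(\Xi)+2K_\Xi K_0^*\big((g',u')-\Xi_0\big)=0,\qquad \Xi=(g',u',\delta^2\tilde w).
\]
Pair its map component with $\partial_u$ and $\partial_w$, using $h_\delta$. At $w=\delta^2\tilde w$ we have
\[
\delta^{-2}\partial_uH_\delta=O(\delta^2),\qquad \delta^{-2}\partial_wH_\delta=\partial_w^2H_0(u',0)\tilde w+O(\delta).
\]
So the resulting system for $(g',u',\tilde w)$ is smooth at $\delta=0$, and there it is triangular. The $g'$- and $u'$-equations form the system \eqref{eq:deturck} for the restricted target, whose linearisation is $L_0$. The last equation determines $\tilde w$ algebraically from $g'$, $u'$ and their derivatives. Hence the linearisation at $\delta=0$ is bijective on smooth sections, and there is a formal power series solution in $\delta$.

By Borel's lemma, this is the Taylor series of a smooth family $\Xi_\delta=(g_\delta,u_\delta,\delta^2\tilde w_\delta)$. Its density $\cD$ is smooth in $\delta$, and hence so is its corrected weight $f_\delta$. By Lemma \ref{lem:gauge},
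\begin{equation}\label{eq:approx}
\Phi_\delta(\Xi_\delta,f_\delta)=O(\delta^\infty)
\end{equation}
in $L^2$. The left side is smooth in $(\delta,x)$, so \eqref{eq:approx} holds in every $C^s$.

\subsection{Avoiding resonances}

Let $Q_\delta$ be the quadratic form $D^2\cF_\delta+2\|K^*\cdot\|^2$ at $\Xi_\delta$, computed in the coordinates $(g,u,w)$ with the measure $dm_\delta=e^{-f_\delta}dV_{g_\delta}$. For $\xi=(\dot g,\dot u,\dot w)$ we can write
\[
Q_\delta=A_\delta+\delta^{-2}B_\delta,\qquad B_\delta(\xi)=\frac12\int\partial_w^2H_\delta(u_\delta,0)(\dot w,\dot w)\,dm_\delta .
\]
Since $w=O(\delta^2)$ along $\Xi_\delta$, the form $A_\delta$ is smooth up to $\delta=0$. It satisfies G\aa rding's inequality uniformly in $\delta$. The restriction of $A_0$ to $\{\dot w=0\}$ is the form of $L_0$. Let $\sigma_1(\delta)\leq\sigma_2(\delta)\leq\cdots$ be the eigenvalues of $Q_\delta$ with respect to a fixed $L^2$ norm. They are locally Lipschitz for $\delta>0$.

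We claim that there is $c>0$ such that, for small $\delta$, every unit eigenvector $\xi$ with eigenvalue $|\sigma|\leq c$ satisfies
\begin{equation}\label{eq:monotone}
(\partial_\delta Q_\delta)(\xi)\geq1 .
\end{equation}
Testing the eigenvalue equation against $(0,0,(\partial_w^2H_\delta)^{-1}\dot w)$ gives
\begin{equation}\label{eq:wsmall}
\delta^{-2}\|\dot w\|_{L^2}^2\leq C\|\xi\|_{H^1}^2 .
\end{equation}
Next, $\|\xi\|_{H^1}\to\infty$ as $(\delta,\sigma)\to0$. Otherwise, a subsequence would converge weakly in $H^1$ and strongly in $L^2$ to a unit vector. By \eqref{eq:wsmall}, the limit would have $\dot w=0$. Testing against variations with $\dot w=0$ would show that it lies in $\ker L_0$, which is trivial.

So if $c$ and $\delta$ are small, G\aa rding's inequality gives $A_\delta(\xi)-\sigma\geq C^{-1}\|\xi\|^2_{H^1}$. Using $\delta^{-2}B_\delta(\xi)=\sigma-A_\delta(\xi)$ and \eqref{eq:wsmall}, we find
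\[
(\partial_\delta Q_\delta)(\xi)=\frac2\delta\big(A_\delta(\xi)-\sigma\big)+O\big(\|\xi\|_{H^1}^2\big).
\]
This proves \eqref{eq:monotone}.

Wherever $\sigma_j$ is differentiable, its derivative is $(\partial_\delta Q_\delta)(\xi)$ for some unit eigenvector $\xi$. Thus $\sigma_j'\geq1$ almost everywhere on $\{|\sigma_j|<c\}$. It follows that, for small $\eta$, the set
\[
\{\delta\in[\eta,2\eta]:|\sigma_j(\delta)|\leq\eta^{n+2}\}
\]
has measure at most $2\eta^{n+2}$. Since $Q_\delta(\xi)\geq C^{-1}\|\xi\|_{H^1}^2-C\delta^{-2}\|\xi\|_{L^2}^2$, Weyl's law shows that this set is empty for $j>C\eta^{-n}$. The union over $j$ has measure at most $C\eta^2<\eta$. So there is a sequence $\delta\downarrow0$ along which
\begin{equation}\label{eq:gap}
\min_j|\sigma_j(\delta)|\geq(\delta/2)^{n+2}.
\end{equation}

\subsection{Exact solutions}

Along this sequence, fix the measure $dm_\delta$ and set
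\[
\cG_\delta(\xi)=\Phi_\delta(\Xi_\delta+\xi)+2K_{\Xi_\delta+\xi}K^*_{\Xi_\delta}\xi .
\]
By \eqref{eq:approx}, $\cG_\delta(0)=O(\delta^\infty)$, and $D\cG_\delta(0)$ represents $Q_\delta$ up to an error $O(\delta^\infty)$. This operator is the sum of a uniformly elliptic operator with uniformly smooth coefficients and a zeroth order term of size $O(\delta^{-2})$ in every $C^s$. By \eqref{eq:gap} and elliptic estimates, for each $s$ there is $N_s$ such that its inverse $C^{s,1/2}\to C^{s+2,1/2}$ has norm at most $\delta^{-N_s}$ for small $\delta$.

The second derivative of $\cG_\delta$ is $O(\delta^{-2})$ near $0$. The contraction principle on the ball of radius $\delta^{N_s+3}$ therefore gives a zero $\xi_\delta=O(\delta^\infty)$ of $\cG_\delta$. By uniqueness, any two values of $s$ give the same zero for small $\delta$.

The corrected weight of $\Xi_\delta+\xi_\delta$ is $f_\delta+O(\delta^\infty)$, and by Lemma \ref{lem:gauge} it makes $\Xi_\delta+\xi_\delta$ a coupled soliton. The operator $L$ of this soliton differs from $D\cG_\delta(0)$ by $O(\delta^\infty)$, so it is invertible. This completes the proof of Lemma \ref{lem:stiff}. \qed

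\begin{thebibliography}{BGK}

\bibitem[Be]{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Bo]{Bo} C. B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math. \textbf{134} (1998).

\bibitem[BGK]{BGK} C. Boyer, K. Galicki and J. Koll\'ar, \emph{Einstein metrics on spheres}, Ann. of Math. \textbf{162} (2005).

\bibitem[BL]{BL} K. Broder and R. A. Lafuente, \emph{$T^2$-invariant Einstein metrics on closed 4-manifolds}, arXiv:2610.18219.

\bibitem[BW]{BW} T. Buttsworth and H. Wood, \emph{A compact non-K\"ahler shrinking Ricci soliton}, arXiv:2611.20552.

\bibitem[CS]{CS} A. C.-P. Chu and D. Stern, \emph{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem[FL]{FL} H. Fang and Y. Li, \emph{On the rigidity of generalized cylinders}, arXiv:2611.33641.

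\bibitem[J]{J} G. Jensen, \emph{Einstein metrics on principal fibre bundles}, J. Differential Geom. \textbf{8} (1973).

\bibitem[Ko]{Ko} N. Koiso, \emph{Rigidity and infinitesimal deformability of Einstein metrics}, Osaka J. Math. \textbf{19} (1982).

\bibitem[Kr]{Kr} K. Kr\"oncke, \emph{Rigidity and infinitesimal deformability of Ricci solitons}, J. Geom. Anal. \textbf{26} (2016).

\bibitem[LS]{LS} M. Li and S. Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem[LZ]{LZ} Y. Li and W. Zhang, \emph{Rigidity of complex projective spaces in Ricci shrinkers}, Calc. Var. Partial Differential Equations \textbf{62} (2023).

\bibitem[L1]{L1} J. Lott, \emph{Some geometric properties of the Bakry--\'Emery--Ricci tensor}, Comment. Math. Helv. \textbf{78} (2003).

\bibitem[L2]{L2} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. \textbf{85} (2010).

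\bibitem[MM]{MM} A. Malchiodi and M. Montenegro, \emph{Boundary concentration phenomena for a singularly perturbed elliptic problem}, Comm. Pure Appl. Math. \textbf{55} (2002).

\bibitem[M]{M} R. M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem[N]{N} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. \textbf{63} (1956).

\bibitem[O]{O} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[P1]{P1} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. \textbf{30}, 1997.

\bibitem[P2]{P2} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[RT]{RT} P. Reiser and F. Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature}, arXiv preprint, 2024.

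\bibitem[SY]{SY} J.-P. Sha and D. Yang, \emph{Positive Ricci curvature on compact simply connected 4-manifolds}, Proc. Sympos. Pure Math. \textbf{54}, Part 3, 1993.

\bibitem[SZ]{SZ} A. Sun and J. J. Zhu, \emph{Rigidity of spherical product Ricci solitons}, arXiv preprint, 2021.

\bibitem[T]{T} T. Tao, \emph{On the universality of potential well dynamics}, Dyn. Partial Differ. Equ. \textbf{14} (2017).

\bibitem[WZ]{WZ} M. Wang and W. Ziller, \emph{Einstein metrics on principal torus bundles}, J. Differential Geom. \textbf{31} (1990).

\end{thebibliography}

\end{document}
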